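# Persistent cup products and volume

Claude

*Autonomous unpublished manuscript*

## Abstract

The barcode of a Vietoris–Rips filtration records how long cohomology classes survive. The persistent cohomology ring also records how they multiply. We show that this extra information bounds volume from below.

Suppose that, on an $n$-dimensional Riemannian polyhedron, the cup product of the classes of degrees $k_1+\dots+k_\ell=n$ surviving to scales $r_1,\dots,r_\ell$ has tensor rank $R\geq1$. We prove that the volume is at least $c_n\,r_1^{k_1}\cdots r_\ell^{k_\ell}\,R/(1+\log R)^n$. This is sharp up to the constant $c_n$.

As an application, we replace the factor $\exp(C\sqrt{\log\kappa})$ in Gromov's 1983 systolic bounds for Betti numbers and simplicial height by $(\log\kappa)^n$. The same method bounds simplicial volume by $2^nh^n\operatorname{vol}$, where $h$ is the volume entropy. It also shows that aspherical manifolds of zero minimal entropy have vanishing $\ell^2$-Betti numbers and Euler characteristic.

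## 1 Introduction

*Persistent homology* follows homology classes through a filtration and summarizes their lifetimes in a *barcode*. For a metric space $X$, the usual filtration is by the *Vietoris–Rips complexes* $\mathrm{VR}_r(X)$, whose simplices are the finite subsets of diameter less than $r$.

In *cohomology*, the classes surviving over an interval form a ring, the *image ring*. Contessoto, Mémoli, Stefanou and Zhou [11] used its length to define the *persistent cup-length*. They proved that this invariant is stable and computable, and that it separates a torus from $\mathbb S^1\vee\mathbb S^2\vee\mathbb S^1$. Finer invariants and faster algorithms followed in [23, 12].

In this paper we ask which geometric quantity persistent products detect that the lifetimes of the classes miss. Our answer is volume. A space of small volume can have many long bars, but it cannot have many long bars that multiply non-trivially into the top degree.

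**Some inequalities related to the cup product.** The fundamental class of a closed Riemannian manifold survives until twice the filling radius [22]. Gromov's filling inequality [16] therefore bounds volume below by the $n$-th power of the length of one bar. Balacheff, Karam and Parlier [4] proved an inequality with several scales, in the style of Minkowski's second theorem, for one non-zero product of $n$ classes in $H^1(M;\mathbb Z_2)$.

For manifolds with a large amount $\kappa$ of topology, Gromov [16, §6.4], [17, §3.C] proved
$$\frac{\operatorname{vol}}{\operatorname{sys}^n}\ \geq\ c_n\,\frac{\kappa}{\exp(C_n\sqrt{\log\kappa})}.\tag{1}$$
Here $\operatorname{sys}$ is the systole, and $\kappa$ can be the simplicial height or a Betti number of an aspherical manifold. He obtained the denominator $(\log\kappa)^n$ for the real simplicial volume. For the integral invariants, (1) is the best general bound known to us. The same loss appears in [2, 3].

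### Our contributions

Cohomology is taken over an arbitrary field. A *Riemannian polyhedron* is a finite connected simplicial complex with compatible Riemannian metrics on its simplices, equipped with the length metric. Closed connected Riemannian manifolds are examples. We write $P_r^k(X)\subseteq H^k(X)$ for the classes that survive to scale $r$ (Defn. 4).

**Theorem 1** (Volume inequality). *Let $X$ be an $n$-dimensional Riemannian polyhedron. Let $k_1,\dots,k_\ell$ be positive integers with sum $n$, and let $r_1,\dots,r_\ell>0$. If the cup product*
$$P^{k_1}_{r_1}(X)\times\dots\times P^{k_\ell}_{r_\ell}(X)\longrightarrow H^n(X)\tag{2}$$
*has tensor rank at least $R$, where $R$ is a positive integer, then*
$$\operatorname{vol}(X)\ \geq\ \frac{1}{(4n)^n}\cdot\frac{R}{(1+\log R)^n}\cdot r_1^{k_1}\cdots r_\ell^{k_\ell}.$$

Up to constants, the case $R=1$ contains both the filling inequality and the inequality of [4]. For every choice of degrees and scales there are examples, with $R$ arbitrarily large, that attain the bound up to a factor depending only on $n$ (Ex. 8). We do not determine the best dimensional constant.

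**A sharp systolic inequality.** For a map $\varphi:X\to K(G,1)$, let $\operatorname{sys}(X,\varphi)$ be the infimal length of a loop whose image is not null-homotopic.

**Theorem 2** (Systolic inequality). *In each of the following cases, if $\kappa\geq1$ then*
$$\frac{\operatorname{vol}(X)}{\operatorname{sys}(X,\varphi)^n}\ \geq\ \frac1{(12n)^n}\cdot\frac{\kappa}{(1+\log\kappa)^n}.$$

* *(a) $X$ is a closed oriented Riemannian $n$-manifold or pseudomanifold, and $\kappa$ is the least number of simplices, counted with multiplicity, in an integral singular cycle representing $\varphi_*[X]$.*
* *(b) $X$ is a closed oriented aspherical Riemannian $n$-manifold, $\varphi=\mathrm{id}$, and $\kappa=\dim H^k(X)$ with $0<k<n$.*
* *(c) $X$ is a Riemannian polyhedron of dimension $n=2$, $\varphi$ is an isomorphism on $\pi_1$, and $\kappa$ is the least number of triangles in a simplicial complex with fundamental group $G$.*

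The number in (a) is the simplicial height, up to a dimensional factor. The number in (c) is the simplicial complexity of [3]. The dependence on $\kappa$ is optimal in (a) for all $n\geq2$, in (b) for even $n$, and in (c); see Rmk. 15.

**Volume entropy.** Our method also works at arbitrarily large scales in the universal cover. Let $h(M)$ be the exponential growth rate of the volume of balls in $\widetilde M$. Let $\|M\|$ be the simplicial volume, and let $\|M\|_{\mathcal F}$ be the integral foliated simplicial volume, recalled in §C.2.

**Theorem 3** (Entropy inequality). *Every closed connected oriented Riemannian $n$-manifold satisfies*
$$\|M\|\leq 2^n\,h(M)^n\operatorname{vol}(M).$$
*If $M$ is aspherical, the same bound holds for $\|M\|_{\mathcal F}$, and*
$$|\chi(M)|\ \leq\ \sum_k b_k^{(2)}(M)\ \leq\ 2^{2n+1}\,h(M)^n\operatorname{vol}(M).$$

The first inequality was known with constant $n!$ by Gromov [15], and with $n!/n^{n/2}$ by Besson, Courtois and Gallot [5]. Hyperbolic manifolds require a constant of at least $e^{-n+o(n)}$, by [15, 20]. So $2^n$ is optimal up to the base of the exponential.

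For aspherical manifolds, Sauer [26] bounded $\ell^2$-Betti numbers by volume under a lower Ricci curvature bound. Braun and Sauer [7] did so under an upper bound on the volumes of unit balls in $\widetilde M$. Thm. 3 needs no local hypothesis. In particular, $\chi(M)=0$ whenever the infimum of $h^n\operatorname{vol}$ over all metrics is zero. Gromov [18] asked whether $\|M\|=0$ already suffices; we do not settle that question.

**The method and its sources.** We cut $X$ repeatedly along nearly minimal separating sets. This technique is due to Papasoglu [25], building on work of Guth [19], and was refined by Nabutovsky [24]. Alpert [1] used it to bound simplicial volume, observing that each point left after the last cut accounts for $2^n$ simplices. We compare the minimal cuts with the random partitions of Calinescu, Karloff and Rabani [10].

The main new step is to center these partitions at the points left after the last cut, so that the number of those points is bounded in terms of its own logarithm. The other two are a formula for cup products across different scales, and the use of $n$ independent equivariant partitions in Thm. 3.

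All proofs are given in the appendices.

## 2 Persistent cup-rank

In §2.1 we describe the image rings of a Riemannian polyhedron. In §2.2 we define the rank used in Thm. 1 and give examples. The proofs are in §A.

### 2.1 Image rings

Call a continuous map $f:X\to\mathrm{VR}_r(X)$ *close* if each $f(x)$ lies in a simplex whose vertices belong to the open ball $B(x,r/2)$. Including the vertices of a fine triangulation gives a close map. Any two close maps are joined by the straight-line homotopy. We denote their homotopy class by $\iota_r$.

**Definition 4** (Surviving classes). The graded ring $P_r(X)$ is the image of $\iota_r^*:H^*(\mathrm{VR}_r(X))\to H^*(X)$.

For a closed manifold and small $a>0$, the map $\iota_a$ is a homotopy equivalence [21, 22]. In that case $P_r(X)$ is the image ring of [11] over $[a,r]$, and its length is the persistent cup-length of that interval.

**Proposition 5.** *Let $X$ and $X'$ be Riemannian polyhedra.*

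1. *If $g:X\to X'$ is $L$-Lipschitz, then $g^*P_{Lr}(X')\subseteq P_r(X)$.*
2. *If $3r\leq\operatorname{sys}(X,\varphi)$, then $\varphi$ factors through $\iota_r$ up to homotopy. In particular, $P_r(X)=H^*(X)$ if $X$ is aspherical and $3r\leq\operatorname{sys}(X,\mathrm{id})$.*
3. *For every $L>1$, the space $X$ is $L$-bi-Lipschitz homeomorphic to a* Euclidean polyhedron, *that is, one made of flat Euclidean simplices.*

### 2.2 Cup-rank and examples

**Definition 6** (Persistent cup-rank). The **persistent cup-rank** of $X$ in degrees $(k_i)$ and at scales $(r_i)$ is the tensor rank of (2). This is the least $R$ such that
$$\alpha_1\smile\dots\smile\alpha_\ell=\sum_{j=1}^R\lambda_{j1}(\alpha_1)\cdots\lambda_{j\ell}(\alpha_\ell)\,\eta_j$$
for some linear forms $\lambda_{ji}$ on $P^{k_i}_{r_i}(X)$ and some classes $\eta_j\in H^n(X)$.

The cup-rank is at least the dimension of the span of the products. For a closed oriented manifold and $\ell=2$, it is the matrix rank of the Poincaré pairing between $P_{r_1}^k$ and $P^{n-k}_{r_2}$.

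**Example 7** (Lifetimes alone do not suffice). Take the flat product of two circles of lengths $a\geq b$. By Prop. 5, its two generators survive to $a/3$ and $b/3$, and their product survives to $b/3$. By Thm. 1, every 2-dimensional polyhedron with such a non-zero product has area at least $ab/576$.

Now take the wedge of the same two circles with a round sphere of radius $b$. It also has classes of degrees $1,1,2$ that survive to $a/3,b/3,b/3$ (see [22] for the sphere). Its area is $4\pi b^2$, however large $a$ is.

**Example 8** (Sharpness of Thm. 1). For infinitely many $b$ there is a connected cubic graph with first Betti number $b$ and girth at least $c\log b$ [13]. It has $3(b-1)$ edges. Let $X$ be the product of $n$ copies of this graph, of which $k_i$ are scaled to have systole $3r_i$. Then
$$\operatorname{vol}(X)\leq\Big(\frac{9b}{c\log b}\Big)^n r_1^{k_1}\cdots r_\ell^{k_\ell}.$$
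By Prop. 5, the classes pulled back from a factor of systole $3r_i$ lie in the ring $P_{r_i}(X)$. Hence the products (2) span $H^n(X)$, and Thm. 1 applies with $R=b^n$. The two bounds agree up to a factor depending only on $n$.

## 3 Separating flags

In §3.1 we bound the cup-rank by the number of vertices of a separating flag. In §3.2 we find flags with few vertices. The proofs are in §B.

Throughout this section, $X$ is an $n$-dimensional Euclidean polyhedron. We write $\operatorname{vol}_k$ for $k$-dimensional measure, so $\operatorname{vol}_0$ counts points. We set $\dim\emptyset=-1$.

### 3.1 Flags and cup products

**Definition 9** (Separating flag). A **flag** is a chain $X=Y_0\supseteq Y_1\supseteq\dots\supseteq Y_n$ of closed semialgebraic sets such that
$$\dim Y_j\leq n-j,\qquad \dim(Y_j\cap\operatorname{Sing}Y_i)<n-j\quad\text{for } i<j.\tag{3}$$
Here $\operatorname{Sing}Y_i$ is the set of points of $Y_i$ near which $Y_i$ is not a topological $(n-i)$-manifold. The points of the finite set $Y_n$ are the **vertices** of the flag.

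The flag is **$(s_1,\dots,s_n)$-separating** if, for each $j$, every connected component of $Y_{j-1}\setminus Y_j$ lies in an open ball of $X$ of radius $s_j$.

**Proposition 10** (Flags bound the cup-rank). *Let $s_1\geq\dots\geq s_n>0$, and suppose that $X$ has an $(s_1,\dots,s_n)$-separating flag with $N$ vertices.*

1. *Put $K_i=k_1+\dots+k_i$, with $K_0=0$ and $K_\ell=n$. If $s_{K_{i-1}+1}<r_i/2$ for all $i$, then (2) has tensor rank at most $2^nN$.*
2. *If $s_1<r/2$, there are a triangulation $T$ of $X$ and a surjective simplicial map $g:T\to Q$ with the following properties. It is onto on $\pi_1$, it is injective on at most $2^nN$ of the $n$-simplices, and $\iota_r$ factors through it.*

### 3.2 Flags with few vertices

Let $S\subset X$ be a totally ordered finite set, and let $\rho>0$. If $d(x,S)\leq\rho$, the *center* of $x$ is the first $p\in S$ with $d(x,p)\leq\rho$.

**Definition 11** (Cut). The **cut** $Z=Z(S,\rho)$ is the set of points at distance exactly $\rho$ from their center.

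Write $U_t(S)=\{x:d(x,S)\leq t\}$ and $H_m=1+\frac12+\dots+\frac1m$. The next lemma is a coarea version of the estimate in [10].

**Lemma 12** (Random cuts). *Let $W\subseteq X$ be semialgebraic of dimension at most $k$, where $k\geq1$. Let $t\geq0$ and $\tau>0$. Suppose that each point of $W$ is within distance $t+\tau$ of at most $m$ points of $S$. Choose $\rho\in(t,t+\tau)$ and the order on $S$ uniformly and independently. Then*
$$\mathbb E\,\operatorname{vol}_{k-1}(W\cap Z)\ \leq\ \frac{H_m}{\tau}\,\operatorname{vol}_k\big(W\cap U_{t+\tau}(S)\big).$$

One could cut up all of $X$ by taking $S$ to be a net, but volume does not bound the size of a net. We instead take $S$ among the vertices of a nearly minimal flag, and modify the flag only near $S$.

**Proposition 13** (Flags with few vertices). *Let $s_1\geq\dots\geq s_n>0$, and let $q$ be a positive integer with*
$$q>\frac{(nH_q)^n\operatorname{vol}(X)}{s_1\cdots s_n}.$$
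*Then $X$ has an $(s_1,\dots,s_n)$-separating flag with fewer than $q$ vertices.*

Thms. 1 and 2 follow by combining Props. 10 and 13.

## A Proofs and details for §2 (persistent cup-rank)

**Proof of Prop. 5.** (1) The map $g$ induces a simplicial map $\mathrm{VR}(g):\mathrm{VR}_r(X)\to\mathrm{VR}_{Lr}(X')$. Choose close representatives of $\iota_r$ and $\iota_{Lr}$. Both $\mathrm{VR}(g)\circ\iota_r$ and $\iota_{Lr}\circ g$ send $x$ into a simplex with vertices in $B(g(x),Lr/2)$. So they are linearly homotopic.

(2) We define $\psi:\mathrm{VR}_r(X)\to K(G,1)$. On vertices let it be $\varphi$, and on each edge let it be the image under $\varphi$ of a shortest path. The boundary of a triangle comes from a loop of length less than $3r$, so $\psi$ extends over the triangles. It extends over the higher simplices by asphericity.

Represent $\iota_r$ using a fine subdivision of $X$ whose edges have length less than $r$. Each edge and the corresponding shortest path form a loop of length less than $2r$. Hence $\psi\iota_r$ and $\varphi$ agree on $\pi_1$, and are therefore homotopic.

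(3) Take the $m$-th edgewise subdivision of $X$. Up to scaling and translation, its simplices belong to a finite list independent of $m$. The metric tensor varies by $O(1/m)$ on each of them. For large $m$, replace each simplex by the flat simplex with the same edge lengths. These flat metrics agree on common faces, and they change lengths by a factor $1+O(1/m)$. ∎

## B Proofs and details for §3 (separating flags)

We use the following standard facts.

* Shortest paths in a finite Euclidean polyhedron are broken lines with a bounded number of segments [8, Ch. I.7]. Hence each function $d(p,\cdot)$ is semialgebraic.
* Finitely many semialgebraic subsets of $X$ can be triangulated simultaneously [6, Ch. 9]. In particular, if $\dim Y_i\leq n-i$, then $\operatorname{Sing}Y_i$ is semialgebraic of dimension less than $n-i$.
* On a non-empty semialgebraic set $W$, all but finitely many level sets of a semialgebraic function have dimension less than $\dim W$ [6, Ch. 9].
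* A semialgebraic set $W\subseteq X$ of dimension at most $k$ has finite $k$-volume. For $u$ that is 1-Lipschitz and $w\geq0$ Borel, the coarea formula [14, 3.2.22] gives
$$\int_{\mathbb R}\int_{W\cap\{u=\rho\}}w\,d\mathrm{vol}_{k-1}\,d\rho\ \leq\ \int_W w\,d\mathrm{vol}_k.$$

### B.1 Proof of Prop. 10

Given a flag, choose a triangulation $T_0$ in which all $Y_j$ are subcomplexes. Let $T$ be its barycentric subdivision. The *level* $\operatorname{lev}(v)$ of a vertex of $T$ is the largest $j$ with $v\in Y_j$.

Order the vertices of each simplex of $T$ by decreasing dimension of the corresponding simplices of $T_0$. Thus an $n$-simplex is written $[v_0,\dots,v_n]$, where $v_j$ is the barycenter of an $(n-j)$-simplex. Call it *rainbow* if $\operatorname{lev}(v_j)=j$ for all $j$. Part (3) below is the count used in [1].

**Lemma 14.**

1. *An edge of $T$ joining two vertices of level $j<n$ lies in $Y_j\setminus Y_{j+1}$.*
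2. *If $[v_0,\dots,v_n]$ is not rainbow, then $\operatorname{lev}(v_j)=\operatorname{lev}(v_{j+1})=j$ for some $j<n$.*
3. *Each point of $Y_n$ is the last vertex of at most $2^n$ rainbow simplices.*

**Proof.** (1) The edge lies in the union of the two open simplices of $T_0$ whose barycenters it joins. Both lie in $Y_j\setminus Y_{j+1}$.

(2) The levels are non-decreasing, because the sets $Y_j$ are closed. Also $\operatorname{lev}(v_j)\leq j$, by dimension. In particular $\operatorname{lev}(v_0)=0$. Let $j+1$ be the first index at which the level is smaller than the index.

(3) A rainbow simplex ending at $y$ corresponds to a chain $y=\sigma_0<\sigma_1<\dots<\sigma_n$ in $T_0$, where $\sigma_i$ is an $i$-simplex of $Y_{n-i}$. By (3) in Defn. 9, the set $Y_{n-i}$ is an $i$-manifold near $y$. So exactly two $i$-simplices of $Y_{n-i}$ contain $\sigma_{i-1}$. There are two choices at each of the $n$ steps. ∎

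**Proof of Prop. 10.** A *cluster* is a connected component of the graph spanned by the vertices of $T$ of one level. By Lem. 14(1), a cluster of level $j<n$ lies in a ball of radius $s_{j+1}$. Choose such a ball, and let $c(v)$ be its center for every $v$ in the cluster. A cluster of level $n$ is a single vertex $v$, and we put $c(v)=v$. We may take $T_0$ as fine as we wish.

(1) For $1\leq i\leq\ell$, define a map on vertices by
$$f_i(v)=\begin{cases}c(v),&\operatorname{lev}(v)\geq K_{i-1},\\ v,&\text{otherwise.}\end{cases}$$
Since the $s_j$ are non-increasing, $f_i$ moves each vertex by less than $s_{K_{i-1}+1}<r_i/2$. For $T$ fine enough, $f_i$ is therefore a close simplicial map $T\to\mathrm{VR}_{r_i}(X)$.

Each $\alpha_i\in P_{r_i}^{k_i}(X)$ is thus represented by $f_i^*a_i$ for an alternating simplicial cocycle $a_i$. We choose $a_i$ to depend linearly on $\alpha_i$. By the Alexander–Whitney formula, the product of the $\alpha_i$ is represented by the cochain
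$$[v_0,\dots,v_n]\ \longmapsto\ \prod_{i=1}^\ell a_i\big(f_i(v_{K_{i-1}}),\dots,f_i(v_{K_i})\big).\tag{4}$$

Suppose the simplex is not rainbow. Take $j$ from Lem. 14(2), and take $i$ with $K_{i-1}\leq j<K_i$. The vertices $v_j$ and $v_{j+1}$ lie in one cluster of level at least $K_{i-1}$. Hence $f_i(v_j)=f_i(v_{j+1})$, and the $i$-th factor of (4) vanishes.

For a rainbow simplex $\sigma$, let $\lambda_{\sigma i}(\alpha_i)$ be the $i$-th factor of (4). Let $\sigma^*$ be the dual cochain, which is a cocycle because $\dim X=n$. Then
$$\alpha_1\smile\dots\smile\alpha_\ell=\sum_{\sigma\text{ rainbow}}\lambda_{\sigma1}(\alpha_1)\cdots\lambda_{\sigma\ell}(\alpha_\ell)\,[\sigma^*].$$
By Lem. 14(3), the sum has at most $2^nN$ terms.

(2) Let $g$ send each vertex to its cluster, and let $Q$ consist of the images of the simplices of $T$. By Lem. 14, the map $g$ is injective on at most $2^nN$ of the $n$-simplices. Every edge of $Q$ is the image of an edge, and clusters are connected. So edge loops lift, and $g$ is onto on $\pi_1$. Finally, $c$ defines a close map $T\to\mathrm{VR}_r(X)$ that factors through $g$. ∎

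### B.2 Proof of Thm. 1 and the results in §3.2

**Proof of Lem. 12.** For $p\in S$, put
$$\nu_p(x)=\#\{p'\in S: d(x,p')\leq d(x,p)\}.$$
Given $\rho$, a point $x$ with $d(x,p)=\rho$ has center $p$ with probability $1/\nu_p(x)$. By Fubini's theorem and the coarea inequality,
$$
\begin{aligned}
\mathbb E\,\operatorname{vol}_{k-1}(W\cap Z)
&=\frac1\tau\sum_{p\in S}\int_t^{t+\tau}\int_{W\cap\{d(\cdot,p)=\rho\}}\frac{d\mathrm{vol}_{k-1}}{\nu_p}\,d\rho\\
&\leq\frac1\tau\int_W\ \sum_{p:\,d(x,p)\leq t+\tau}\frac1{\nu_p(x)}\ d\mathrm{vol}_k(x).
\end{aligned}
$$
List the points $p$ in the last sum by increasing distance from $x$. The $i$-th has $\nu_p(x)\geq i$, so the sum is at most $H_m$. The sum is empty outside $U_{t+\tau}(S)$. ∎

We record two properties of cuts.

**(C1)** The complement of $Z(S,\rho)$ is the disjoint union of the open set $\{d(\cdot,S)>\rho\}$ and the open *cells*
$$\{x: d(x,p)<\rho,\ \ d(x,p')>\rho\text{ for all }p'<p\},\qquad p\in S.$$
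In particular, $Z$ is closed and semialgebraic.

**(C2)** Suppose $Y_0,\dots,Y_{j-1}$ satisfy (3). For all but finitely many $\rho$, and for every order on $S$, the set $Y_j=Y_{j-1}\cap Z$ also satisfies (3).

To see (C2), note that $Z$ lies in finitely many spheres of radius $\rho$. For all but finitely many $\rho$, intersecting with these spheres lowers the dimension of each non-empty set among $Y_{j-1}$ and $Y_{j-1}\cap\operatorname{Sing}Y_i$, $i\leq j-1$.

**Proof of Prop. 13.** *Step 1: a nearly minimal flag.* Fix $\delta>0$. Given $Y_0,\dots,Y_{j-1}$, call a closed semialgebraic set $Y_j\subseteq Y_{j-1}$ *admissible* if it satisfies (3) and each component of $Y_{j-1}\setminus Y_j$ lies in an open ball of radius $s_j$.

Admissible sets exist: apply (C1) and (C2) to a finite $(s_j/2)$-net, with $s_j/2<\rho<s_j$. For $j=1,\dots,n$ in turn, choose an admissible $Y_j$ whose $(n-j)$-volume is within $\delta$ of the infimum.

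*Step 2: comparison with random cuts.* Let $S\subset X$ be any set of $q$ points, and let $t\geq0$ and $\tau>0$ satisfy $t+\tau\leq s_j$. We claim that
$$\operatorname{vol}_{n-j}\big(Y_j\cap U_t(S)\big)\ \leq\ \frac{H_q}{\tau}\operatorname{vol}_{n-j+1}\big(Y_{j-1}\cap U_{t+\tau}(S)\big)+\delta.\tag{5}$$
For $\rho\in(t,t+\tau)$ and an order on $S$, consider the closed set
$$Y'=\big(Y_j\cap\{d(\cdot,S)\geq\rho\}\big)\ \cup\ \big(Y_{j-1}\cap Z(S,\rho)\big).$$
By (C2), it satisfies (3) for almost every $\rho$. By (C1), a component of $Y_{j-1}\setminus Y'$ lies either in a cell or in $\{d(\cdot,S)>\rho\}$. In the first case it lies in a ball of radius $\rho<s_j$. In the second case it lies in a component of $Y_{j-1}\setminus Y_j$.

So $Y'$ is admissible, and $\operatorname{vol}_{n-j}(Y_j)\leq\operatorname{vol}_{n-j}(Y')+\delta$. Cancelling the part of $Y_j$ that was kept gives
$$\operatorname{vol}_{n-j}\big(Y_j\cap U_t(S)\big)\leq\operatorname{vol}_{n-j}(Y_{j-1}\cap Z)+\delta.$$
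Taking expectations and applying Lem. 12 proves (5).

*Step 3: centering at the vertices.* Suppose that $Y_n$ has at least $q$ points, and let $S$ consist of $q$ of them. Put $\tau_j=s_j/n$ and $t_j=\tau_{j+1}+\dots+\tau_n$, so that $t_n=0$. Since the $s_j$ are non-increasing, $t_j+\tau_j=t_{j-1}\leq s_j$. Applying (5) with $(t,\tau)=(t_j,\tau_j)$ for $j=n,\dots,1$ gives
$$q=\operatorname{vol}_0\big(Y_n\cap U_0(S)\big)\leq\frac{(nH_q)^n\operatorname{vol}(X)}{s_1\cdots s_n}+C\delta.$$
The constant $C$ depends only on $q$ and the $s_j$. For small $\delta$ this contradicts the hypothesis. ∎

**Proof of Thm. 1.** By Prop. 5(1) and (3), letting $L\to1$, we may assume that $X$ is Euclidean. By graded commutativity we may assume $r_1\geq\dots\geq r_\ell$. Fix $0<\theta<1$, and put $s_j=\theta r_i/2$ for $K_{i-1}<j\leq K_i$.

Let $q=\lceil R/2^n\rceil$. By Prop. 10(1), every $(s_1,\dots,s_n)$-separating flag has at least $q$ vertices. So the hypothesis of Prop. 13 fails, and
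$$R\leq2^nq\leq\frac{(4nH_q)^n\operatorname{vol}(X)}{\theta^n\,r_1^{k_1}\cdots r_\ell^{k_\ell}}.$$
Now use $H_q\leq1+\log q\leq1+\log R$, and let $\theta\to1$. ∎

## C Systolic and entropy inequalities

### C.1 Proof of Thm. 2

**Proof.** Put $r=\operatorname{sys}(X,\varphi)/3$. In case (b), we have $P_r(X)=H^*(X)$ by Prop. 5(2). By Poincaré duality, the cup-rank in degrees $(k,n-k)$ at scales $(r,r)$ equals $\kappa$. Thm. 1 gives the claim.

In cases (a) and (c), we may assume that $X$ is Euclidean. Take an $(s,\dots,s)$-separating flag with $N$ vertices, where $s<r/2$. Let $g:T\to Q$ be given by Prop. 10(2). By Prop. 5(2), the map $\varphi$ factors through $g$ up to homotopy. We claim that $\kappa\leq2^nN$.

In case (a), the fundamental cycle of $T$ has coefficients $\pm1$. Its image in $Q$ has at most $2^nN$ simplices, counted with multiplicity. Ordering the vertices of $Q$ and mapping to $K(G,1)$ turns this image into a singular cycle representing $\varphi_*[X]$.

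In case (c), the map $g$ is onto on $\pi_1$. It is also injective on $\pi_1$, because $\varphi$ is. So $\pi_1(Q)\cong G$, and $Q$ has at most $4N$ triangles.

In both cases, the hypothesis of Prop. 13 must fail for $q=\lceil\kappa/2^n\rceil$. Hence
$$\kappa\leq\big(2n(1+\log\kappa)\big)^n\operatorname{vol}(X)/s^n.$$
Letting $s\to\operatorname{sys}(X,\varphi)/6$ completes the proof. ∎

**Remark 15** (Sharpness of Thm. 2). For each $n\geq2$, congruence covers give closed oriented hyperbolic $n$-manifolds with volume $v\to\infty$ and systole at least $c\log v$; see [9] and [17, §3.C]. For these manifolds, $\operatorname{vol}/\operatorname{sys}^n\leq Cv/(\log v)^n$. It remains to see that $\kappa\geq c'v$.

In (a), $\kappa$ is at least the simplicial volume, which is proportional to $v$. In (b) with $n$ even, $|\chi|$ is proportional to $v$, so some Betti number is at least $c'v$. In (c), the cup product on $H^1$ of a complex with the fundamental group of a genus $\gamma$ surface has tensor rank at least $2\gamma$. So the complex has at least $2\gamma$ triangles.

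### C.2 Proof of Thm. 3

Let $\Gamma=\pi_1(M)$ act on a standard probability space $\Omega$, preserving the measure, and put $\mathsf L=L^\infty(\Omega;\mathbb Z)$. A *parametrized fundamental cycle* is a cycle $\sum u_j\otimes\sigma_j$ in the coinvariants $(\mathsf L\otimes C_*(\widetilde M))_\Gamma$ that is homologous to an ordinary fundamental cycle. Its norm is $\sum\int|u_j|$. The number $\|M\|_{\mathcal F}$ is the infimum of these norms over all $\Omega$. Following a suggestion of Gromov, Schmidt [27] proved
$$\sum_kb_k^{(2)}(M)\leq2^{n+1}\|M\|_{\mathcal F}.\tag{6}$$

**Proof of Thm. 3.** An $L$-bi-Lipschitz change of metric alters $h^n\operatorname{vol}$ by a factor of at most $L^{2n}$. So we may assume that $M$ is a Euclidean polyhedron. Lemmas 12 and 14 and properties (C1) and (C2) are local, so they apply on bounded parts of $\widetilde M$.

*Step 1: an invariant random flag.* Let $S\subset\widetilde M$ be a $\Gamma$-orbit, and let $t=\operatorname{diam}M$. For $\rho>t$, every point of $\widetilde M$ is within distance $\rho$ of $S$. Let $F$ be a fundamental domain consisting of one lift of each open simplex of $M$.

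Let $m(\tau)$ be the largest number of points of $S$ in a closed ball of radius $t+\tau$. Then $\limsup_{\tau\to\infty}H_{m(\tau)}/\tau\leq h(M)$. Fix $\lambda>h(M)$, and choose $\tau$ with $H_{m(\tau)}/\tau\leq\lambda$.

Let $\Omega=([0,1]^n)^S$, with the product measure and the shift action. Almost every $\omega\in\Omega$ defines $n$ total orders on $S$, one from each coordinate. These orders are independent, and each is uniform on every finite subset. Choose $\rho_1,\dots,\rho_n\in(t,t+\tau)$ independently and uniformly. Let $Z_j$ be the cut defined by $\rho_j$ and the $j$-th order, and put
$$Y_j=Z_1\cap\dots\cap Z_j.$$

For fixed radii, only finitely many configurations of these sets occur near $\overline F$. By (C2) and equivariance, almost every choice of radii therefore gives a flag for all orders at once. Apply Lem. 12 to $W=Y_{j-1}\cap F$, conditionally on the earlier choices, for each $j$. This gives
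$$\mathbb E\,\#(Y_n\cap F)\leq\lambda^n\operatorname{vol}(M).\tag{7}$$
Fix radii that give a flag for all orders, and for which (7) holds with the expectation taken over $\omega$ alone.

*Step 2: a fixed triangulation.* Only finitely many closed balls with centers in $S$ and radii $\rho_j$ meet $F$. Intersect these balls and their spheres with the open simplices of $F$, and project the resulting sets to $M$. Triangulate $M$ compatibly with these sets and with its original simplices, and lift the triangulation.

This gives a $\Gamma$-invariant triangulation of $\widetilde M$ in which every $Y_j(\omega)$ is a subcomplex. Let $T$ be its barycentric subdivision. The triangulation $T$ does not depend on $\omega$, although the levels of its vertices do.

For a vertex $v$ of level $j<n$, let $f_\omega(v)\in S$ be its center with respect to the $(j+1)$-st radius and order. For a vertex of level $n$, use the first radius and order. Then $f_{\gamma\omega}(\gamma v)=\gamma f_\omega(v)$. For fixed $v$, the value $f_\omega(v)$ is measurable in $\omega$ and ranges over a finite set.

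An edge between two vertices of level $j<n$ misses $Z_{j+1}$, by Lem. 14(1). So it lies in one cell, and its ends have the same image. By Lem. 14(2), the map $f_\omega$ is therefore injective on the vertices of an $n$-simplex only if that simplex is rainbow.

*Step 3: the cycle.* Let $E$ be a contractible free $\Gamma$-complex, with $E=\widetilde M$ if $M$ is aspherical. The group acts freely on tuples of points of $S$, and $E$ is contractible. By induction on $k$, we can thus assign to each $(p_0,\dots,p_k)\in S^{k+1}$ a singular $k$-simplex in $E$, equivariantly and compatibly with faces.

Define $\psi_\omega:C_*(T)\to C_*(E)$ as follows. A simplex on whose vertices $f_\omega$ is not injective goes to zero. For any other simplex, sort the images of its vertices by the first order. Take the singular simplex assigned to the sorted tuple, multiplied by the sign of the sorting permutation.

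Each $\psi_\omega$ is a chain map that preserves augmentations, and $\psi_{\gamma\omega}\gamma=\gamma\psi_\omega$. On a fixed simplex, $\psi_\omega$ takes finitely many values as $\omega$ varies. So these maps assemble to a chain map
$$\Psi:\mathsf L\otimes C_*(T)\longrightarrow\mathsf L\otimes C_*(E)$$
over the skew group ring $\mathsf L\rtimes\Gamma$. Its source consists of free modules, and its target is a resolution of $\mathsf L$. Hence $\Psi$ is chain homotopic, over this ring, to the map induced by the classifying map $\varphi:M\to E/\Gamma$.

Pass to coinvariants and apply $\Psi$ to the fundamental cycle of $T/\Gamma$. The result is a parametrized cycle representing $\varphi_*[M]$. From each orbit of $n$-simplices, choose the representative whose last vertex lies in $F$. By Step 2, Lem. 14(3) and (7), the norm of the cycle is at most
$$\sum_\sigma\mathbb P(\sigma\text{ is rainbow})\ \leq\ 2^n\,\mathbb E\,\#(Y_n\cap F)\ \leq\ 2^n\lambda^n\operatorname{vol}(M).$$

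*Step 4: conclusion.* Integrating the coefficients over $\Omega$ gives a real cycle representing $\varphi_*[M]$, of no larger norm. By Gromov's mapping theorem [15], the $\ell^1$-seminorm of this class equals $\|M\|$. If $M$ is aspherical, the cycle from Step 3 is itself a parametrized fundamental cycle, so it also bounds $\|M\|_{\mathcal F}$. Letting $\lambda\to h(M)$ proves both bounds.

The last assertion follows from (6) and the identity $\chi(M)=\sum_k(-1)^kb_k^{(2)}(M)$. ∎
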